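\documentclass[12pt,a4paper]{amsart}
\usepackage{amsrefs}
\usepackage[T1]{fontenc}
\usepackage[body={15cm, 24cm}]{geometry}
\usepackage{mathrsfs,amssymb}

\newtheorem{theorem}{\textbf{Theorem}}[section]
\newtheorem{proposition}[theorem]{\textbf{Proposition}}
\newtheorem{lemma}[theorem]{\textbf{Lemma}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\textbf{Definition}}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Chattering in time optimal control]{Stable chattering and Cantor sets\\ of switching times\\ for time optimal control problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the regularity of time optimal trajectories of the differential inclusion $\dot x\in f(x)+[-1,1]\,g(x)$ in $\mathbb R^n$. For every $n\ge4$ we find a nonempty open set of pairs $(f,g)$ for which some uniquely optimal trajectory switches infinitely many times. For $n\ge14$ this happens on an open and dense set of pairs. Thus, chattering of optimal trajectories, and not only of extremals, survives perturbation. The proof rests on an exterior sphere condition for the reachable set at the end of a chattering arc. We also construct a polynomial system in $\mathbb R^{10}$, and two points joined by a time optimal trajectory, such that every control joining them is discontinuous on a set of positive measure. These results answer questions of Agrachev and Sussmann.
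\end{abstract}

\maketitle

\section{Introduction}

We consider trajectories of minimal duration for the differential inclusion
\begin{equation}\label{eq:inc}
\dot x(t)\in F(x(t)),\qquad F(x):=\{f(x)+u\,g(x):\ |u|\le1\},
\end{equation}
where $f$ and $g$ are smooth vector fields on $\mathbb R^n$. Given a closed target $\mathcal S$, the \emph{minimum time function} $T(x)$ is the infimum of the times in which a trajectory starting from $x$ can reach $\mathcal S$. A trajectory attaining the infimum is called \emph{optimal}. Our question is how irregular an optimal trajectory can be.

\medskip

Much is known about $T(\cdot)$ for targets with an inner ball property. It is semiconcave under Petrov's condition \cite{CS0}, and its hypograph satisfies an exterior sphere condition under weaker assumptions \cite{CK}. Cannarsa, Marigonda and Nguyen \cite{CMN} combined this geometry with the dual arc inclusion, and obtained optimality conditions and an $SBV$ regularity theorem. In \cites{CK,CMN} the Hamiltonian $H(x,p)=\max_{v\in F(x)}\langle p,v\rangle$ is assumed to be differentiable in $p\neq0$. The velocity is then $\nabla_pH(x,p)$, so that a trajectory with a dual arc is of class $C^1$. System \eqref{eq:inc} is the simplest one outside that theory. Here
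\[H(x,p)=\langle p,f(x)\rangle+|\langle p,g(x)\rangle|,\]
and the velocity may jump whenever $\langle p,g(x)\rangle$ vanishes. Any description of the optimal feedback has to begin with the structure of these \emph{switching times}.

\medskip

Fuller \cite{F} discovered that the switching times of an optimal trajectory can accumulate, a behaviour known as \emph{chattering}. For arbitrary smooth data no regularity can be expected at all \cite{S86}. Research has therefore concentrated on two classes, generic systems and real analytic systems. They are the subject of the first problem in Agrachev's list \cite{A}.

\medskip

For generic systems in the plane there are finitely many switchings, see \cite{BP}. For $n=3$ we refer to \cite{AS}. In any dimension, Boarotto and Sigalotti \cite{BS} proved that generically the switching times form a countable set, with accumulations of finite order only. In the opposite direction, Kupka \cite{K} and Zelikin and Borisov \cite{ZB} showed that, in high dimension, chattering solutions of the maximum principle persist under perturbation. These solutions are \emph{extremals}, which need not be optimal. The optimality results of \cite{ZB} concern systems with singular arcs of second order, and generic systems have no such arcs \cite{BK}. Second order sufficient conditions such as those of \cite{ASZ} require finitely many switchings. As pointed out in \cite{A}, it was commonly believed, but not proved, that \emph{optimal} chattering cannot be removed by perturbation once the dimension is large enough.

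\medskip

For analytic systems in the plane, an optimal trajectory can be replaced by one with finitely many switchings \cite{S87}. In any dimension, Sussmann \cite{S86} proved that a point which can be reached at all can be reached with a control that is analytic on an open dense set of times. He asked how much more is true. Agrachev \cite{A} asked, in particular, whether two points joined by an optimal trajectory are always joined by one with at most countably many switching times. As far as we know, both this question and the one on stable optimal chattering have remained open.

\medskip

In this paper we answer both. Our first result (Theorem~\ref{thm:opt}) gives a condition on the Lie brackets of length at most five at a point $x_0$, under which a uniquely optimal trajectory passes through $x_0$ with switching times accumulating from both sides. The target can be a point, or a ball satisfying Petrov's condition at the endpoint. We deduce (Theorem~\ref{thm:stable}) that optimal chattering occurs for a nonempty open set of systems in every dimension $n\ge4$, and for an open and dense set of systems when $n\ge14$. In particular, ``countable'' cannot be replaced by ``finite'' in the theorem of \cite{BS}. Our method gives no information on generic systems in dimension three.

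\medskip

The main tool is an exterior sphere condition for the reachable set (Theorem~\ref{thm:sphere}). Bracket conditions of the type we use, and the existence of chattering extremals under them, go back to \cites{K,ZB}. The new point is optimality. We apply Goh's transformation \cite{G} twice, and are left with terms of either sign. Neither the first variation nor the main quadratic term controls them, but the sum of the two does, uniformly over all the scales of the chattering arc. The use of interpolation inequalities to compare the terms of such an expansion is in the spirit of \cite{BM}.

\medskip

Our second result (Theorem~\ref{thm:cantor}) shows that Sussmann's open dense set can have arbitrarily small measure. We construct a polynomial system in $\mathbb R^{10}$ and two points at time distance $1$, such that every control joining them is discontinuous on a set of measure as close to $1$ as we like. With entire instead of polynomial data, the control is also unique. The construction uses an algebraic differential equation whose solutions are concatenations of bumps, an idea of Rubel \cite{R} and Duffin \cite{D}. We add polynomial constraints which confine the bumps to very small neighborhoods of the rational times.

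\medskip

Section~\ref{sec:prel} contains notation. In Section~\ref{sec:stand} we state the bracket hypothesis and construct chattering extremals, and in Section~\ref{sec:main} we prove the main results. An elementary lemma is proved in the Appendix.

\section{Preliminaries and notation}\label{sec:prel}

A \emph{control} is a measurable function with values in $[-1,1]$. The trajectories of \eqref{eq:inc} are the solutions of $\dot x=f(x)+u\,g(x)$ corresponding to controls $u$. We write $\|\cdot\|$ for the Euclidean norm, $e_i$ for the coordinate vectors, and $|J|$ for the length of an interval $J$. A constant is \emph{universal} if it is independent of $n$, $f$ and $g$.

\begin{definition}[Switching times]
A time $t$ is a \emph{switching time} of a trajectory if the trajectory is not smooth in any neighborhood of $t$. A control is \emph{essentially discontinuous} at $t$ if its essential oscillation on $]t-r,t+r[$ does not tend to $0$ as $r\to0$.
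\end{definition}

Where $g\ne0$, an essential discontinuity of the control is a switching time.

\begin{definition}[Lie brackets]
We set $[X,Y]=DY\,X-DX\,Y$, $f_0=f$ and $f_1=g$. For a nonempty word $I$ in the letters $0,1$ we define
\[f_{0I}=[f,f_I],\qquad f_{1I}=[g,f_I],\qquad h_I(x,p)=\langle p,f_I(x)\rangle.\]
\end{definition}

The Jacobi identity gives
\begin{equation}\label{eq:jacobi}
[f_{01},f_I]=f_{01I}-f_{10I},\qquad\text{and in particular}\qquad f_{0101}=f_{1001}.
\end{equation}
Let $\Phi^X_s$ be the local flow of $X$, and let $(\Phi^X_s)^*Z=(D\Phi^X_s)^{-1}Z\circ\Phi^X_s$. Then
\begin{equation}\label{eq:pull}
\partial_s(\Phi^X_s)^*Z=(\Phi^X_s)^*[X,Z].
\end{equation}

\begin{definition}[Dual arcs and extremals]
Given a control $u$, consider the system
\begin{equation}\label{eq:dual}
\dot x=f(x)+u\,g(x),\qquad-\dot p=\big(Df(x)+u\,Dg(x)\big)^{T}p.
\end{equation}
A solution with $p\neq0$ is an \emph{extremal}, with \emph{dual arc} $p$, if $u\,h_1(x,p)=|h_1(x,p)|$ almost everywhere.
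\end{definition}

Along every solution of \eqref{eq:dual}, extremal or not, we have
\begin{equation}\label{eq:hdot}
\dot h_I=h_{0I}+u\,h_{1I}.
\end{equation}

We will use the following classical result once, see \cite{P}.

\begin{theorem}[Mazur's Theorem]\label{thm:mazur}
A continuous convex function on a separable Banach space is G\^ateaux differentiable on a dense set.
\end{theorem}

\section{Standing hypothesis and first consequences}\label{sec:stand}

Consider the sets of words
\begin{align*}
\mathscr A&=\{1,\ 01,\ 001,\ 101,\ 0001,\ 1001,\ 1101\},\\
\mathscr B&=\{00001,\ 01001,\ 11001,\ 01101,\ 11101\}.
\end{align*}
By \eqref{eq:jacobi}, the fourteen brackets
\begin{equation}\label{eq:fourteen}
f,\qquad f_{10001},\qquad f_I\quad(I\in\mathscr A\cup\mathscr B)
\end{equation}
span all brackets of $f$ and $g$ of length at most five.

\begin{definition}[Hypothesis $(C_\varepsilon)$]
Let $\varepsilon>0$. A pair $(x_0,p_0)\in\mathbb R^n\times\mathbb R^n$ satisfies $(C_\varepsilon)$ if, at this pair,
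\begin{enumerate}
\item[(C1)] $g$ and $f_{01}$ are linearly independent, and $h_0>0$;
\item[(C2)] $h_I=0$ for all $I\in\mathscr A$;
\item[(C3)] $h_{10001}<0$, and $|h_I|<\varepsilon|h_{10001}|$ for all $I\in\mathscr B$.
\end{enumerate}
\end{definition}

Whenever $(C_\varepsilon)$ is assumed, we multiply $p_0$ by a positive number so that $h_{10001}(x_0,p_0)=-1$.

\begin{example}[Fuller's problem]
In $\mathbb R^3$, let $g=e_1$ and $f=x_1e_2+(1-x_2^2/2)e_3$. Then $f_{01}=-e_2$, $f_{001}=-x_2e_3$, $f_{0001}=-x_1e_3$, $f_{10001}=-e_3$ and $f_{101}=0$. The pair $(0,e_3)$ satisfies $(C_\varepsilon)$ for every $\varepsilon>0$.
\end{example}

\begin{lemma}\label{lem:est}
Assume $(C_\varepsilon)$. There exists $t_*>0$ such that, for every control, the solution of \eqref{eq:dual} with $(x,p)(0)=(x_0,p_0)$ is defined on $[-t_*,t_*]$ and satisfies
\begin{equation}\label{eq:small}
\begin{gathered}
|h_{10001}+1|\le\varepsilon,\qquad|h_I|\le\varepsilon\quad(I\in\mathscr B),\\
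|h_{1001}|\le2\varepsilon|t|,\qquad|h_{1101}|\le2\varepsilon|t|,\qquad|h_{101}|\le2\varepsilon t^2.
\end{gathered}
\end{equation}
Moreover, $\zeta=(h_1,h_{01},h_{001},h_{0001})$ vanishes at $t=0$ and solves
\begin{equation}\label{eq:zeta}
\dot\zeta_1=\zeta_2,\quad\dot\zeta_2=\zeta_3+r_2,\quad\dot\zeta_3=\zeta_4+r_3,\quad\dot\zeta_4=-u+r_4,\qquad|r_j(t)|\le2\varepsilon|t|^{4-j}.
\end{equation}
\end{lemma}
\begin{proof}
The first line of \eqref{eq:small} holds by continuity if $t_*$ is small. The second follows by integrating \eqref{eq:hdot}, using (C2) and $h_{0101}=h_{1001}$. Finally, \eqref{eq:hdot} gives \eqref{eq:zeta} with $r_2=uh_{101}$, $r_3=uh_{1001}$ and $r_4=h_{00001}+u(h_{10001}+1)$.
\end{proof}

For $a>0$ define the box
\[\mathcal K_a=[0,2a^4]\times[a^3/81,2a^3]\times[0,2a^2]\times[a/2,2a].\]
The next lemma describes one arc between two switchings. It is proved in the Appendix.

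\begin{lemma}\label{lem:step}
There are universal constants $\varepsilon_1,\gamma>0$ with the following property. Let $\varepsilon\le\varepsilon_1$, and let $\zeta$ solve \eqref{eq:zeta} on $[a,13a]$ with $u\equiv1$ and $\zeta(a)\in\mathcal K_a$. Then there exists $b\in[3a,13a]$ such that $\zeta_1(b)=0$, $-\zeta(b)\in\mathcal K_b$, and
\[\zeta_1(t)\ge\gamma\,(b-a)^3\min\{t-a,b-t\}\qquad\text{for all }t\in[a,b].\]
\end{lemma}

If $u\equiv-1$ on $[0,a]$ and $\zeta(0)=0$, then $a^{j-5}\zeta_j(a)=1/(5-j)!+O(\varepsilon)$ with a universal error bound. We decrease $\varepsilon_1$ so that, in this case, $\zeta(a)\in\mathcal K_a$.

\begin{proposition}\label{prop:ext}
Assume $(C_\varepsilon)$ with $\varepsilon\le\varepsilon_1$. There exist sequences $t_j^-\nearrow0$ and $t_j^+\searrow0$, $j\ge0$, with $3\le t_j^\pm/t_{j+1}^\pm\le13$, and an extremal $(\bar x,\bar p)$ on $[t_0^-,t_0^+]\subset[-t_*,t_*]$ which equals $(x_0,p_0)$ at $t=0$, such that the following holds. On the intervals $J$ bounded by consecutive terms of either sequence, the control $\bar u$ is alternately $1$ and $-1$, and the function $\sigma=h_1(\bar x,\bar p)$ satisfies
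\begin{equation}\label{eq:slope}
\bar u(t)\,\sigma(t)\ge\gamma\,|J|^3\,\mathrm{dist}(t,\partial J)\qquad\text{for all }t\in J.
\end{equation}
\end{proposition}
\begin{proof}
For small $b_0>0$, use the control $-1$ on $[0,b_0]$, so that $\zeta(b_0)\in\mathcal K_{b_0}$. Then use the control $1$ up to the time $b_1$ given by Lemma~\ref{lem:step}. System \eqref{eq:zeta} keeps its form under $(\zeta,u)\mapsto(-\zeta,-u)$, so we can continue with the control $-1$ up to a time $b_2$, and so on, as long as $13b_i\le t_*$. The last time obtained lies in $]t_*/13,t_*]$, and the number of steps tends to infinity as $b_0\to0$.

Number these times backwards from the last one, and let $b_0\to0$ along a subsequence such that each of them converges and the control on the last interval does not change. Call the limits $t_0^+>t_1^+>\cdots$. The controls converge in $L^1$, so the solutions of \eqref{eq:dual} converge uniformly. The bounds on the ratios and \eqref{eq:slope} pass to the limit, and \eqref{eq:slope} shows that the limit is an extremal.

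For negative times, apply the same argument to the functions $(-1)^{j-1}\zeta_j(-t)$, which satisfy \eqref{eq:zeta} with the control $u(-t)$.
\end{proof}

\section{Main results}\label{sec:main}

\subsection{An exterior sphere condition}

Let $(\bar x,\bar p)$ be the extremal of Proposition~\ref{prop:ext}. For $k\ge0$ we set $\alpha=t_k^-$, $\beta=t_k^+$ and $\tau=\beta-\alpha$. With any control $u$ on $[\alpha,\beta]$ we associate
\[v(t)=\int_\alpha^t(u-\bar u)\,ds,\qquad w(t)=\int_\alpha^tv\,ds,\qquad Q(u)=\int_\alpha^\beta\big(|\sigma|\,|u-\bar u|+w^2\big)\,dt.\]
Note that $|v|\le2\tau$ and $|w|\le\tau^2$, and that $Q(u)=0$ only if $u=\bar u$ a.e.

\begin{lemma}\label{lem:interp}
There is a universal constant $\Gamma$ such that, for all $k$ and $u$,
\[\int_\alpha^\beta\big(w^2+t^2v^2+v^4\big)\,dt\le\Gamma\,Q(u).\]
\end{lemma}
\begin{proof}
Let $J\subset[\alpha,\beta]$ be one of the intervals in \eqref{eq:slope}. Set $\ell=|J|$ and $m=\int_J|u-\bar u|$. Since $|u-\bar u|\le2$, the points within distance $m/8$ of $\partial J$ contribute at most $m/2$ to this integral. Hence, by \eqref{eq:slope},
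\[\int_J|\sigma|\,|u-\bar u|\ge\frac{\gamma}{16}\,\ell^3m^2.\]
Each of the two outer thirds of $J$ contains a point at which $w^2\le3\ell^{-1}\int_Jw^2$. By the mean value theorem, $v^2\le108\,\ell^{-3}\int_Jw^2$ at some point of $J$. The oscillation of $v$ on $J$ is at most $m$, and $|t|\le3\ell/2$ on $J$. Therefore
\[\int_Jt^2v^2\le\frac94\Big(2\ell^3m^2+216\int_Jw^2\Big).\]
Summing over $J$, we bound $\int_\alpha^\beta t^2v^2$ by a universal multiple of $Q(u)$.

It remains to estimate $\int v^4$. Let $v_0=|v(0)|$. Where $|v(t)|\le8|t|$ we have $v^4\le64\,t^2v^2$. At any other point, $|v(t)|\le v_0+2|t|$ gives $|v(t)|\le4v_0/3$ and $|t|\le v_0/6$, so these points contribute at most $2v_0^5$. On the other hand, $v_0\le2|\alpha|$. Thus $[-v_0/4,0]\subset[\alpha,\beta]$, and $|v|\ge v_0/2$ on this interval. It follows that $v_0^5\le768\int_\alpha^\beta t^2v^2$, and the lemma is proved.
\end{proof}

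We now fix the universal constant
\[\varepsilon_0=\min\{\varepsilon_1,\,1/(24\Gamma)\}.\]

\begin{theorem}\label{thm:sphere}
Assume $(C_{\varepsilon_0})$. There exists $C_0>0$ such that, for all large $k$, every trajectory $x(\cdot)$ on $[\alpha,\beta]$ with control $u$ and $x(\alpha)=\bar x(\alpha)$ satisfies
\begin{equation}\label{eq:sphere}
\big\langle\bar p(\beta),\,x(\beta)-\bar x(\beta)\big\rangle\le C_0\,\|x(\beta)-\bar x(\beta)\|^2-\frac14\,Q(u).
\end{equation}
\end{theorem}
\begin{proof}
For large $k$, all the curves below stay in a fixed small neighborhood of $x_0$. The constants $C$, and those in $O(\cdot)$, may depend on $f,g,x_0,p_0$, but not on $k$ or $u$. We write
\[\varepsilon=\varepsilon_0,\qquad\bar f=f+\bar u\,g,\qquad Y=[g,f]=-f_{01},\qquad\mathcal N=\int_\alpha^\beta(w^2+v^4)\,dt.\]

\medskip

\emph{Step 1 (change of variables).} Define $\eta(t)$ by
\[x(t)=\Phi^g_{v(t)}\big(\Phi^Y_{w(t)}(\eta(t))\big).\]
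Then $\eta(\alpha)=\bar x(\alpha)$. Differentiating, and using $\dot v=u-\bar u$ and $\dot w=v$, we find
\[\dot\eta=\bar f(\eta)+V(\eta),\qquad\text{where}\quad\bar f+V=(\Phi^Y_w)^*\big((\Phi^g_v)^*f+\bar u\,g-vY\big).\]
By \eqref{eq:pull}, the term linear in $v$ cancels. Hence $V$ and $DV$ are $O(|w|+v^2)$, and Taylor's formula gives
\begin{equation}\label{eq:V}
\begin{split}
V={}&w\,[Y,\bar f]+\frac{w^2}2\,[Y,[Y,\bar f]]-\frac{v^2}2\,f_{101}-\frac{v^2w}2\,[Y,f_{101}]\\
&-\frac{v^3}6\,f_{1101}-\frac{v^4}{24}\,f_{11101}+O\big(|w|^3+v^2w^2+|v|^3|w|+|v|^5\big).
\end{split}
\end{equation}
The remainder is $O(\tau(w^2+v^4))$.

Let $\delta=\eta-\bar x$. By the inequalities of Gronwall and Cauchy--Schwarz,
\begin{equation}\label{eq:delta}
\max_{[\alpha,\beta]}\|\delta\|^2\le C\Big(\int_\alpha^\beta(|w|+v^2)\Big)^2\le C\tau\mathcal N.
\end{equation}
The equation for $\bar p$ yields
\[\frac d{dt}\langle\bar p,\delta\rangle=\langle\bar p,V(\bar x)\rangle+O\big(\|\delta\|^2+\|\delta\|(|w|+v^2)\big).\]
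Integrating and using \eqref{eq:delta}, we obtain
\begin{equation}\label{eq:pdelta}
\langle\bar p(\beta),\delta(\beta)\rangle=\int_\alpha^\beta\langle\bar p,V(\bar x)\rangle\,dt+O(\tau\mathcal N).
\end{equation}

\medskip

\emph{Step 2 (the sign of the expansion).} We have $\dot\sigma=h_{01}$ and $[Y,\bar f]=f_{001}+\bar u\,f_{101}$. So $\langle\bar p,[Y,\bar f](\bar x)\rangle=\ddot\sigma$. Moreover, by \eqref{eq:jacobi},
\[[Y,f_{001}]=f_{10001}-f_{01001},\qquad[Y,f_{101}]=f_{11001}-f_{01101}.\]
Inserting the estimates \eqref{eq:small} in \eqref{eq:V}, we get
\begin{align*}
\langle\bar p,V(\bar x)\rangle&\le w\ddot\sigma-\frac{w^2}2+\varepsilon\Big(2w^2+t^2v^2+v^2|w|+\frac{|t||v|^3}3+\frac{v^4}{24}\Big)+C\tau(w^2+v^4)\\
&\le w\ddot\sigma-\frac{w^2}2+(3\varepsilon+C\tau)\big(w^2+t^2v^2+v^4\big).
\end{align*}
Since $\bar u=\mathrm{sign}\,\sigma$ a.e. and $|u|\le1$, two integrations by parts give
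\[\int_\alpha^\beta w\ddot\sigma\,dt=w(\beta)\dot\sigma(\beta)-v(\beta)\sigma(\beta)-\int_\alpha^\beta|\sigma|\,|u-\bar u|\,dt.\]
Therefore, by \eqref{eq:pdelta} and Lemma~\ref{lem:interp},
\begin{equation}\label{eq:main}
\langle\bar p(\beta),\delta(\beta)\rangle+v(\beta)\sigma(\beta)-w(\beta)\dot\sigma(\beta)\le-\Big(\frac12-3\varepsilon\Gamma-C\tau\Big)Q(u).
\end{equation}

\medskip

\emph{Step 3 (the endpoint).} Let $d=x(\beta)-\bar x(\beta)$, and evaluate all functions at $t=\beta$. The definition of $\eta$ gives
\[d=\delta+v\,g(\bar x)+w\,Y(\bar x)+O\big(v^2+w^2+\|\delta\|^2\big).\]
By (C1), $g$ and $Y$ are uniformly independent near $x_0$. Since $v,w,\delta$ are small, it follows that $|v|+|w|\le C(\|d\|+\|\delta\|)$. Recalling \eqref{eq:delta}, we obtain
\[\langle\bar p,d\rangle=\langle\bar p,\delta\rangle+v\sigma-w\dot\sigma+O\big(\|d\|^2+\tau\mathcal N\big).\]
Now use \eqref{eq:main}, together with $\mathcal N\le\Gamma Q(u)$ and $3\varepsilon\Gamma\le1/8$. For $\tau$ small enough this gives \eqref{eq:sphere}.
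\end{proof}

\subsection{Optimality of chattering extremals}

\begin{theorem}\label{thm:opt}
Assume $(C_{\varepsilon_0})$, and let $k$ be large. Consider the closed ball
\[B=\big\{y\in\mathbb R^n:\ \langle\bar p(\beta),y-\bar x(\beta)\rangle\ge2C_0\|y-\bar x(\beta)\|^2\big\},\]
and any closed target $\mathcal S$ with $\bar x(\beta)\in\mathcal S\subseteq B$. Then the restriction of $\bar x(\cdot)$ to $[\alpha,\beta]$ is the unique optimal trajectory from $\bar x(\alpha)$ to $\mathcal S$. It passes through $x_0$ at $t=0$, and its switching times accumulate at $0$ from both sides.
\end{theorem}
\begin{proof}
Suppose that a trajectory leaves $\bar x(\alpha)$ at time $\alpha$ and reaches $y\in B$ at time $\beta-s$, where $0\le s\le\tau$. Extend it to $[\alpha,\beta]$ with the control $0$. Call $u$ the resulting control, and set $d=x(\beta)-\bar x(\beta)$.

For large $k$ we have $\langle\bar p(\beta),f\rangle\ge c:=h_0(x_0,p_0)/2>0$ along the extension. Thus
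\[\langle\bar p(\beta),d\rangle\ge2C_0\|y-\bar x(\beta)\|^2+cs,\qquad\|d\|^2\le2\|y-\bar x(\beta)\|^2+Cs^2,\]
with $C$ independent of $k$. By \eqref{eq:sphere},
\[cs+\frac14\,Q(u)\le C_0Cs^2.\]
If $C_0C\tau<c$, this forces $s=0$ and $Q(u)=0$, that is, $u=\bar u$ a.e. The last assertion follows from Proposition~\ref{prop:ext}, because $g(x_0)\neq0$.
\end{proof}

\begin{remark}
The choice $\mathcal S=\{\bar x(\beta)\}$ gives the problem with fixed endpoints. If $\mathcal S=B$, then $\bar p(\beta)$ is an inner normal to $\mathcal S$ and $H(\bar x(\beta),\bar p(\beta))>0$. So Petrov's condition holds near the endpoint. The theorem is local, and hence it holds on any manifold.
\end{remark}

\subsection{Stability of optimal chattering}

We say that $(f,g)$ \emph{chatters at} $x_0$ if there are two points joined by a unique optimal trajectory, and this trajectory passes through $x_0$ at an accumulation point of its switching times. Pairs of smooth vector fields are given the topology of local uniform convergence of all derivatives.

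\begin{theorem}\label{thm:stable}
\begin{enumerate}
\item[]
\item[(i)] For every $n\ge4$ there is a polynomial pair on $\mathbb R^n$ such that every smooth pair which is close enough to it in $C^4$ on the unit ball chatters at some point.
\item[(ii)] If the brackets \eqref{eq:fourteen} are linearly independent at $x_0$, then $(f,g)$ chatters at $x_0$.
\item[(iii)] Let $n\ge14$. The pairs which chatter at some point contain an open and dense set. For a residual set of pairs, $(f,g)$ chatters at every point of an open dense subset of $\mathbb R^n$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:opt}, in each case it suffices to find $(x_0,p_0)$ satisfying $(C_{\varepsilon_0})$.

\medskip

(i) Fix $0<\mu<\varepsilon_0$ and let $g=e_1$,
\[f=x_1e_2+\Big(1-\frac{x_2^2}2\Big)e_4+\mu\Big(\frac{x_1^2}2\,A+\frac{x_1^3}6\,A'\Big),\qquad A=e_3+\frac{x_4^2}2\,e_4,\quad A'=x_3e_4.\]
A direct computation gives
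\begin{gather*}
f_{01}=-e_2-\mu x_1A-\mu\frac{x_1^2}2A',\qquad f_{101}=-\mu(A+x_1A'),\qquad f_{1101}=-\mu A',\\
f_{001}=-(x_2+\mu x_1x_4)\,e_4+O(\|x\|^4),\qquad f_{1001}=-\mu x_4\,e_4+O(\|x\|^3),\\
f_{0001}=-(1+\mu)\,x_1e_4+O(\|x\|^2).
\end{gather*}
So the seven functions $h_I$, $I\in\mathscr A$, vanish at $(x,p)=(0,e_4)$, and their differentials at this point are
\begin{gather*}
dh_1=dp_1,\qquad dh_{01}=-dp_2,\qquad dh_{001}=-dx_2,\qquad dh_{0001}=-(1+\mu)\,dx_1,\\
dh_{101}=-\mu\,dp_3,\qquad dh_{1101}=-\mu\,dx_3,\qquad dh_{1001}=-\mu\,dx_4.
\end{gather*}
These differentials are linearly independent.

At $(0,e_4)$, system \eqref{eq:dual} reads $\dot x=e_4+ue_1$, $\dot p=0$. Thus \eqref{eq:hdot} gives $h_{10001}=-(1+\mu)$ and $h_{01001}=-\mu$, while $h_I=0$ for the other four words of $\mathscr B$. Also, $h_0=1$, $g=e_1$ and $f_{01}(0)=-e_2$. Hence $(0,e_4)$ satisfies $(C_{\varepsilon_0})$.

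The map $(h_I)_{I\in\mathscr A}$ involves derivatives of $f,g$ of order at most three, and it is a submersion at $(0,e_4)$. After a small $C^4$ perturbation of $(f,g)$ it still has a zero close to $(0,e_4)$. Conditions (C1) and (C3) are open and involve derivatives of order at most four, so they hold at that zero.

\medskip

(ii) Choose $p_0$ such that $h_0=1$, $h_{10001}=-1$, and $h_I=0$ for all $I\in\mathscr A\cup\mathscr B$.

\medskip

(iii) The free nilpotent Lie algebra of step five on two generators has dimension $2+1+2+3+6=14$. Its simply connected group is diffeomorphic to $\mathbb R^{14}$. The left invariant generators, extended trivially to $\mathbb R^n$, form a pair $(f^*,g^*)$ whose brackets \eqref{eq:fourteen} are independent everywhere.

For an open ball $U$, let $\mathcal O_U$ be the set of pairs whose brackets \eqref{eq:fourteen} are independent at some point of $U$. This set is open. To see that it is dense, consider $(1-\lambda)(f,g)+\lambda(f^*,g^*)$. A suitable minor of order $14$, evaluated at the center of $U$, is a polynomial in $\lambda$ which does not vanish at $\lambda=1$. So it does not vanish for small $\lambda\neq0$. By (ii), any $\mathcal O_U$ proves the first assertion. The intersection of the sets $\mathcal O_U$ over a countable base of balls proves the second.
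\end{proof}

\subsection{Analytic systems}

This subsection does not use the previous ones, and its notation is independent of theirs.

\begin{theorem}\label{thm:cantor}
Let $0<\epsilon<1$. There exist a polynomial vector field $f$ and a constant vector field $g\neq0$ on $\mathbb R^{10}$, a point $x^*$, and a compact set $K\subset[0,1]$ of Lebesgue measure greater than $1-\epsilon$, such that:
\begin{enumerate}
\item[(i)] the origin is joined to $x^*$ by an optimal trajectory, of duration $1$;
\item[(ii)] every control which steers the origin to $x^*$ is essentially discontinuous at every point of $K$.
\end{enumerate}
If $f$ is allowed to be entire, one can also arrange that only one trajectory joins the origin to $x^*$.
\end{theorem}
\begin{proof}
The state is $(s,\xi,y,z)\in\mathbb R\times\mathbb R^3\times\mathbb R^4\times\mathbb R^2$, and it starts from the origin at $t=0$. The first four equations are
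\begin{equation}\label{eq:chain}
\dot s=1,\qquad\dot\xi_1=\xi_2,\qquad\dot\xi_2=\xi_3,\qquad\dot\xi_3=u.
\end{equation}
The others will not contain $u$. We fix $N=43$, $M=87$, and an integer $L>4/\epsilon$.

\medskip

\emph{Step 1 (bumps).} For $k=1,\dots,4$ set
\[\kappa_k=\frac1{k+1},\qquad\Delta=5\xi_2^2-6\xi_1\xi_3,\qquad P_k=\Delta^3-729\,\kappa_k^6\,\xi_1^4.\]
Consider a solution of \eqref{eq:chain} on $[0,1]$ such that
\begin{equation}\label{eq:variety}
\xi(0)=\xi(1)=0,\qquad P_1P_2P_3P_4=0\quad\text{on }[0,1].
\end{equation}
We call \emph{bump} a connected component of the set of times $\{\xi_1\ne0\}$. On a bump, the function $\rho=\xi_1^{1/3}$ is locally of class $W^{3,\infty}$, and
\[\Delta=9\rho^4(\dot\rho^2-2\rho\ddot\rho).\]
By \eqref{eq:variety} and continuity, $\dot\rho^2-2\rho\ddot\rho$ is constantly equal to one of the numbers $\kappa_k^2$. We call $k$ the \emph{type} of the bump and write $\kappa=\kappa_k$. Differentiating, we get $\rho'''=0$. So $\rho$ is a quadratic polynomial vanishing at both ends of the bump. Let $a$ be the end at which $\dot\rho=\kappa$, and let $b$ be the other end. With
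\[\tau=b-a,\qquad m=\frac{a+b}2,\qquad\theta=\frac{t-a}{\tau}\in\,]0,1[,\]
we have
\begin{equation}\label{eq:bump}
\rho=\kappa\,\tau\,\theta(1-\theta),\qquad u=\kappa^3\big(15(1-2\theta)^3-9(1-2\theta)\big).
\end{equation}
Both signs of $\tau$ are possible, and $\xi_1$ has the sign of $\tau$. Almost everywhere outside the bumps we have $\xi=0$.

By \eqref{eq:bump}, $|u|\le6\kappa^3<1$ on a bump, $u$ tends to $\pm6\kappa^3$ at its two ends, and $\xi=0$ at both ends. In particular, finitely many disjoint bumps of any lengths and types can be inserted in any interval on which $\xi$ vanishes.

\medskip

\emph{Step 2 (the variable $y$).} The polynomial $G_k=\prod_{i\ne k}P_i$ vanishes at $\xi=0$ and on bumps of type different from $k$. On bumps of type $k$ it is a fixed nonzero multiple of $\rho^{36}$, while $\xi_1=\rho^3$ and $\Delta=9\kappa^2\rho^4$. Every integer greater than $5$ is a sum of threes and fours. Hence, for each $j\ge43$, there is a polynomial $W_{k,j}(\xi)$, divisible by $G_k$, which on bumps of type $k$ is a fixed nonzero multiple of $\rho^{j-1}$. We normalize it so that, on these bumps,
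\[\int_a^bW_{k,j}\,dt=\tau^j,\qquad\text{and therefore}\qquad\int_a^bs\,W_{k,j}\,dt=m\,\tau^j.\]
The second identity follows from the symmetry of $\rho$ about $m$. We let
\begin{equation}\label{eq:y}
\dot y=W_{1,M}\,(1,s,s,1)-W_{2,N}\,e_3-W_{3,N}\,e_4-W_{4,M}\,(1,s,0,0)+2W_{4,M+1}\,e_2.
\end{equation}
Then $\dot y=0$ a.e. outside the bumps. The following table gives the change of $y$ over a bump. It also states a \emph{rule} for each type, which we are going to enforce.
\[\begin{array}{c|l|l}
\text{type}&y(b)-y(a)&\text{rule}\\ \hline
1&\tau^M(1,m,m,1)&y(a)=0\rule{0pt}{2.6ex}\\
2&-\tau^Ne_3&\tau^{3MN}=L^My_1^{3M+1}\\
3&-\tau^Ne_4&\tau^{3MN}=L^My_1^{3M+1}\\
4&-\tau^M(1,m-2\tau,0,0)&y(b)=0
\end{array}\]
Note that $y_1$ and $y_2$ are constant on bumps of types $2$ and $3$.

\medskip

\emph{Step 3 (enforcing the rules).} On a bump of type $k$ we have
\[\rho=\frac{\Delta}{9\kappa^2\xi_1},\qquad\dot\rho=\frac{\xi_2\,\rho}{3\xi_1},\qquad\theta=\frac12\Big(1-\frac{\dot\rho}\kappa\Big),\qquad\frac1\tau=\frac{\kappa\,\theta(1-\theta)\,\rho^2}{\xi_1}.\]
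Thus $\theta$ and $1/\tau$ are polynomials in $\xi$ and $1/\xi_1$, which depend only on $k$. By \eqref{eq:bump} and \eqref{eq:y}, the differences $y(t)-y(a)$ and $y(t)-y(b)$ are polynomials in $(s,\theta,\tau)$, again depending only on $k$.

So, at any time in the bump, the rule of type $k$ is equivalent to the vanishing of a fixed vector valued polynomial in $(s,\theta,\tau,y)$. Multiply it by a large power of $1/\tau$, substitute the formulas above, and then multiply by a large power of $\xi_1$. We obtain a vector valued polynomial $R_k(s,\xi,y)$ which, at each time in a bump of type $k$, vanishes if and only if the bump obeys its rule. We complete the system by
\begin{equation}\label{eq:z}
\dot z_1=(P_1P_2P_3P_4)^2+\sum_{k=1}^4G_k^2\,\|R_k\|^2,\qquad\dot z_2=\phi(s)\,\xi_1,
\end{equation}
where $\phi$ is an entire function, positive on $[0,1]$. For $\phi\equiv1$ the system is polynomial.

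Let $\mathscr T$ be the set of trajectories of \eqref{eq:chain}, \eqref{eq:y}, \eqref{eq:z} on $[0,1]$ which start from the origin and satisfy $\xi(1)=0$, $y(1)=0$, $z_1(1)=0$. Equivalently, \eqref{eq:variety} holds, all bumps obey their rules, and $y(1)=0$. The set $\mathscr T$ contains the trajectory with $u=0$. It is compact for uniform convergence, because the controls form a weakly compact set and the system is solved by successive integrations.

\medskip

\emph{Step 4 (the times at which $y\ne0$).} We claim that every trajectory in $\mathscr T$ satisfies $y=0$ on the compact set
\[K_0=[0,1]\setminus\bigcup_{0<p<q}\Big]\frac pq-\frac3{Lq^3},\,\frac pq+\frac3{Lq^3}\Big[,\]
where $p$ and $q$ are integers.

First, $y_1\neq0$ inside every bump. For types $1$ and $4$ this holds because $y_1$ is strictly monotone and vanishes at one end. For types $2$ and $3$ it follows from the rule. So every bump is contained in a component of $\{y\ne0\}$.

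Let $J$ be such a component. Then $y=0$ on $\partial J$, and $J$ contains a bump, so $y_1\not\equiv0$ on $J$. Only bumps of types $1$ and $4$ change $y_1$, and each of them changes it by a nonzero amount. Each of them also has an end at which $y=0$, and this end must belong to $\partial J$. Hence $J$ contains exactly two such bumps, one at each of its ends. Between them, $y_1$ and $y_2$ are constant, and $y_1=\tau^M$ for the value of $\tau$ of either bump. Since $M$ is odd, the two bumps have the same $\tau$, which we call $\tau_0$. If they had the same type, the condition $y(a)=0$ or $y(b)=0$ would give them opposite signs of $\tau$. So one has type $1$ and the other has type $4$.

Let $m_0$ be the midpoint of the bump of type $1$. The constancy of $y_2$ shows that the other midpoint is $m_0+2\tau_0$. Therefore all points of $J$ are at distance less than $3|\tau_0|$ from $m_0$. Set $q=(L|\tau_0|)^{-1/3}$. By their rule, all bumps of types $2$ and $3$ in $J$ satisfy
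\[|\tau|^N=|\tau_0|^M/q.\]
They have equal lengths, so they are finitely many. Together they change $(y_3,y_4)$ by $\pm\tau_0^M(m_0,1)$. It follows that $q$ and $p=qm_0$ are integers, and $0<p<q$ because $0<m_0<1$. Since $|\tau_0|=1/(Lq^3)$, the interval $J$ does not meet $K_0$. The claim is proved.

Conversely, let $0<p<q$ be integers, and set $\tau_0=1/(Lq^3)$ and $\tau_1=(\tau_0^M/q)^{1/N}$. Place two bumps of length $\tau_0$, of types $1$ and $4$, with midpoints $p/q$ and $p/q+2\tau_0$. Between them, place $p$ bumps of type $2$ and $q$ bumps of type $3$, of length $\tau_1$. Take $\tau>0$ for all of them. They fit, because $(p+q)\tau_1\le2q\tau_0^2\le\tau_0$. Starting from $y=0$, these bumps obey the rules and bring $y$ back to $0$. We call this configuration the \emph{run at} $p/q$. It lies within distance $3/(Lq^3)$ of $p/q$, and it strictly increases $z_2$.

\medskip

\emph{Step 5 (conclusion).} Let $z^*$ be the maximum of $z_2(1)$ on $\mathscr T$. Let $x^*$ be the point with $s=1$, $\xi=0$, $y=0$ and $z=(0,z^*)$. It can be reached from the origin. Since $\dot s=1$, every trajectory reaching it has duration $1$. This proves (i), and shows that every such trajectory belongs to $\mathscr T$ and maximizes $z_2(1)$.

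Take one of these trajectories, and two points $t_1<t_2$ of $K_0$. By Step~4, $y(t_1)=y(t_2)=0$, and neither point lies inside a bump. Suppose that $[t_1,t_2]$ contains no bump. Then $\xi$ and $y$ vanish on this interval, and we can insert in it the run at $p/q$, for suitable $p$ and large $q$. This gives an element of $\mathscr T$ with a larger value of $z_2(1)$, a contradiction. So $[t_1,t_2]$ contains a whole bump. By \eqref{eq:bump}, the essential oscillation of $u$ on $[t_1,t_2]$ is at least $12\kappa_4^3=12/125$.

Thus (ii) holds for the compact set $K$ of the non-isolated points of $K_0$. Since $K_0\setminus K$ is countable, the measure of $K$ is at least
\[1-\frac6L\sum_{q\ge2}\frac1{q^2}>1-\frac4L>1-\epsilon.\]

\medskip

\emph{Step 6 (uniqueness).} Let $X$ be the separable Banach space of the entire functions $\phi(s)=\sum_jc_js^j/j!$ with real coefficients and norm $\sum_j|c_j|<\infty$. The set of the components $\xi_1$ of the trajectories in $\mathscr T$ does not depend on $\phi$. The function
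\[\Psi(\phi)=\max_{\mathscr T}\int_0^1\phi\,\xi_1\,dt\]
is convex and continuous on $X$. By Theorem~\ref{thm:mazur}, it is G\^ateaux differentiable at some $\phi$ which is so close to $1$ that it is positive on $[0,1]$. Every maximizer for this $\phi$ defines a subgradient $\psi\mapsto\int_0^1\psi\,\xi_1\,dt$ of $\Psi$ at $\phi$, and the subgradient is unique. Since $X$ contains the polynomials, all maximizers have the same $\xi_1$. Hence they have the same control.
\end{proof}

\begin{remark}
The set $K$ is nowhere dense, in agreement with Sussmann's theorem. No control joining the two points agrees a.e. with a Riemann integrable function. Unlike the trajectories of Theorem~\ref{thm:opt}, those of Theorem~\ref{thm:cantor} are abnormal, since they keep the nondecreasing variable $z_1$ constant. We make no claim that the dimension $10$ is the smallest possible.
\end{remark}

\appendix

\section{Proof of Lemma \ref{lem:step}}

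\begin{proof}
The rescaling $\zeta_j(t)\mapsto a^{j-5}\zeta_j(at)$ preserves \eqref{eq:zeta}, so we may assume $a=1$.

Suppose first that $r_2=r_3=r_4=0$, and write $\zeta(1)=(c_1,\dots,c_4)\in\mathcal K_1$. Then
\[\zeta_1(1+s)=c_1+c_2s+c_3\frac{s^2}2+c_4\frac{s^3}6-\frac{s^4}{24}.\]
The function $s^{-4}\zeta_1(1+s)$ is strictly decreasing for $s>0$. It is positive at $s=2$, because $c_4\ge1/2$ and $c_2>0$. It is negative at $s=12$, because $c_j\le2$. So it has exactly one zero $\ell$, and $2<\ell<12$. The numbers $d_j=c_j\ell^{j-5}\ge0$ satisfy
\[d_1+d_2+\frac{d_3}2+\frac{d_4}6=\frac1{24}.\]
Hence, at $b=1+\ell$,
\begin{align*}
-\zeta_2(b)&=\ell^3\big(\tfrac16-d_2-d_3-\tfrac12d_4\big)\in\big[\tfrac1{24}\ell^3,\tfrac16\ell^3\big],\\
-\zeta_3(b)&=\ell^2\big(\tfrac12-d_3-d_4\big)\in\big[\tfrac14\ell^2,\tfrac12\ell^2\big],\\
-\zeta_4(b)&=\ell\,(1-d_4)\in\big[\tfrac34\ell,\ell\big].
\end{align*}
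Since $2b/3<\ell<b$, these three numbers lie in the interiors of the last three factors of $\mathcal K_b$.

The zero $b$ is simple, so it depends continuously on $\zeta(1)$. As $\mathcal K_1$ is compact and $\dot\zeta_1(1)\ge1/81$, there are universal constants $\nu,\nu'>0$ such that $[b-\nu,b+\nu]\subset\,]3,13[$ and
\[\dot\zeta_1\ge\nu\ \text{ on }[1,1+\nu],\qquad\zeta_1\ge\nu'\ \text{ on }[1+\nu,b-\nu],\qquad\dot\zeta_1\le-\nu\ \text{ on }[b-\nu,b+\nu].\]

Now let $\tilde\zeta$ solve \eqref{eq:zeta} with $u\equiv1$ and the same initial value. Then $\|\tilde\zeta-\zeta\|\le C\varepsilon$ on $[1,13]$, with $C$ universal. The first equation of \eqref{eq:zeta} has no error term, so $\tilde\zeta_1$ is also $C\varepsilon$-close to $\zeta_1$ in $C^1$. If $\varepsilon$ is smaller than a universal constant, the three inequalities above hold for $\tilde\zeta_1$ with right-hand sides $\nu/2$, $\nu'/2$ and $-\nu/2$. Moreover, $\tilde\zeta_1$ has a zero $\tilde b\in[b-\nu,b+\nu]$ with $|\tilde b-b|=O(\varepsilon)$. By compactness, the strict inclusions found above persist, so that $-\tilde\zeta(\tilde b)\in\mathcal K_{\tilde b}$. Finally, $\tilde\zeta_1(1)\ge0$, and the three inequalities give $\tilde\zeta_1(t)\ge c\min\{t-1,\tilde b-t\}$ on $[1,\tilde b]$ with a universal $c>0$. Since $\tilde b-1\le12$, the lemma holds with $\gamma=c/12^3$.
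\end{proof}

\begin{bibdiv}
\begin{biblist}

\bib{A}{article}{
author={Agrachev, Andrei A.},
title={Some open problems},
book={title={Geometric control theory and sub-Riemannian geometry}, series={Springer INdAM Ser.}, volume={5}, publisher={Springer}},
date={2014},
pages={1--13},
}

\bib{AS}{article}{
author={Agrachev, Andrei A.},
author={Sigalotti, Mario},
title={On the local structure of optimal trajectories in $\mathbb R^3$},
journal={SIAM J. Control Optim.},
volume={42},
date={2003},
pages={513--531},
}

\bib{ASZ}{article}{
author={Agrachev, Andrei A.},
author={Stefani, Gianna},
author={Zezza, PierLuigi},
title={Strong optimality for a bang-bang trajectory},
journal={SIAM J. Control Optim.},
volume={41},
date={2002},
pages={991--1014},
}

\bib{BM}{article}{
author={Beauchard, Karine},
author={Marbach, Fr\'ed\'eric},
title={A unified approach of obstructions to small-time local controllability for scalar-input systems},
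note={arXiv:2205.14114},
}

\bib{BS}{article}{
author={Boarotto, Francesco},
author={Sigalotti, Mario},
title={Time-optimal trajectories of generic control-affine systems have at worst iterated Fuller singularities},
journal={Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire},
volume={36},
date={2019},
pages={327--346},
}

\bib{BK}{article}{
author={Bonnard, Bernard},
author={Kupka, Ivan},
title={Generic properties of singular trajectories},
journal={Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire},
volume={14},
date={1997},
pages={167--186},
}

\bib{BP}{book}{
author={Boscain, Ugo},
author={Piccoli, Benedetto},
title={Optimal syntheses for control systems on 2-D manifolds},
publisher={Springer},
place={Berlin},
date={2004},
}

\bib{CMN}{article}{
author={Cannarsa, Piermarco},
author={Marigonda, Antonio},
author={Nguyen, Khai T.},
title={Optimality conditions and regularity results for time optimal control problems with differential inclusions},
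journal={J. Math. Anal. Appl.},
volume={427},
date={2015},
note={arXiv:1311.4415},
}

\bib{CK}{article}{
author={Cannarsa, Piermarco},
author={Nguyen, Khai T.},
title={Exterior sphere condition and time optimal control for differential inclusions},
journal={SIAM J. Control Optim.},
volume={49},
date={2011},
note={arXiv:1110.1387},
}

\bib{CS0}{article}{
author={Cannarsa, Piermarco},
author={Sinestrari, Carlo},
title={Convexity properties of the minimum time function},
journal={Calc. Var. Partial Differential Equations},
volume={3},
date={1995},
pages={273--298},
}

\bib{D}{article}{
author={Duffin, Richard J.},
title={Rubel's universal differential equation},
journal={Proc. Nat. Acad. Sci. U.S.A.},
volume={78},
date={1981},
pages={4661--4662},
}

\bib{F}{article}{
author={Fuller, A. T.},
title={Study of an optimum non-linear control system},
journal={J. Electronics Control},
volume={15},
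date={1963},
pages={63--71},
}

\bib{G}{article}{
author={Goh, B. S.},
title={Necessary conditions for singular extremals involving multiple control variables},
journal={SIAM J. Control},
volume={4},
date={1966},
pages={716--731},
}

\bib{K}{article}{
author={Kupka, Ivan},
title={The ubiquity of Fuller's phenomenon},
book={title={Nonlinear controllability and optimal control}, publisher={Dekker}, place={New York}},
date={1990},
pages={313--350},
}

\bib{P}{book}{
author={Phelps, Robert R.},
title={Convex functions, monotone operators and differentiability},
series={Lecture Notes in Mathematics},
volume={1364},
edition={2},
publisher={Springer},
place={Berlin},
date={1993},
}

\bib{R}{article}{
author={Rubel, Lee A.},
title={A universal differential equation},
journal={Bull. Amer. Math. Soc. (N.S.)},
volume={4},
date={1981},
pages={345--349},
}

\bib{S86}{article}{
author={Sussmann, H\'ector J.},
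title={A weak regularity theorem for real analytic optimal control problems},
journal={Rev. Mat. Iberoamericana},
volume={2},
date={1986},
pages={307--317},
}

\bib{S87}{article}{
author={Sussmann, H\'ector J.},
title={The structure of time-optimal trajectories for single-input systems in the plane: the general real analytic case},
journal={SIAM J. Control Optim.},
volume={25},
date={1987},
pages={868--904},
}

\bib{ZB}{book}{
author={Zelikin, M. I.},
author={Borisov, V. F.},
title={Theory of chattering control},
publisher={Birkh\"auser},
place={Boston},
date={1994},
}

\end{biblist}
\end{bibdiv}
\end{document}
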